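# Range Mode and Set Intersection Beyond the Quadratic Tradeoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 2003, answering range mode queries in space $n^2/K$ has taken time about $\sqrt K$. The same tradeoff for set intersection was conjectured to be optimal. For both problems we reduce the query time to $(\log K)^{O(1)}$ for all $K$ up to $2^{\Omega(\sqrt{\log n/\log\log n})}$. In space $n^{2-\varepsilon}$ we reduce it from about $n^{\varepsilon/2}$ to $n^{O(\varepsilon^2\log^2(1/\varepsilon))}$. A second construction answers intersection queries among $N$ subsets of a universe of size $D=N^{\Theta(1)}$ polynomially faster than scanning, using only $N^{1+\varepsilon}D$ preprocessing time and space. This breaks the $O(mn)$ bound at every density $m=n^{1+\Omega(1)}$ for descendant modes in DAGs, transitive closure, and unweighted undirected all-pairs shortest paths.

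## 1. Introduction

Zhou et al. [1] compute the most frequent color (the *mode*) of every subtree of a colored tree in linear time. They identify two neighboring problems as hard: modes of array ranges, and modes of the sinks reachable from a vertex of a DAG. Both problems can encode set intersection. We give new upper bounds for all three.

We use a word RAM with words of logarithmic length and measure space in words. All algorithms are deterministic and all bounds are worst case. Logarithms are binary, and $\tilde O$ hides polylogarithmic factors.

### Previous results

**Range mode.** Krizanc, Morin and Smid [2] obtained space $O(n^2/T^2)$ with query time $O(T\log n)$, for $T\le\sqrt n$. Later improvements are polylogarithmic. Chan et al. [3] obtain space $O(n+n^2/(T^2\log n))$ with time $O(T)$. Petersen and Grabowski [4] obtain space $O(n^2\log\log n/\log^2 n)$ with constant time.

**Set intersection.** Given sets of total size $n$, a query asks whether two of them intersect. The classical structure has space $O(n+n^2/T^2)$ and time $O(T)$ [5, 6]. The *Strong SetDisjointness conjecture* [6] asserts that space $\tilde\Omega(n^2/T^2)$ is necessary. Many conditional lower bounds rest on it, including one for range mode [7].

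**Thin matrix products.** Let $X,Y$ be $N\times D$ matrices with rows $X_i,Y_j$. In refuting the 3SUM and APSP hypotheses, Alman and Vassilevska Williams [8] gave a data structure for the inner products $\langle X_i,Y_j\rangle$. For $D\le N^{1/18}$ it has preprocessing time $O(N^2/D^{0.063})$ and query time $O(D^{0.437})$. Majdoddin [9] improved the exponents and extended the method to $D\le N^{0.172}$. Karingula and Lovett [10] simplified its offline version.

### New results

**Theorem 1 (range mode).** There is an absolute constant $c_0>0$ with the following property. Let $2\le K\le n^{c_0}$ be an integer and put $\eta=\log K/\log n$. An array of length $n$ can be preprocessed in polynomial time into $O(n^2/K)$ words, so that a mode of any range and its frequency can be found in time
$$O(\log^4K)+K^{O(\eta\log^2(1/\eta))}.$$
The second term can be omitted when $\log K\le c_0\sqrt{\log n/\log\log n}$.

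| Space | Previous query time | New query time |
|---|---|---|
| $n^2/\log^C n$ | $(\log n)^{C/2-O(1)}$ | $O((\log\log n)^4)$ |
| $n^2/2^{c_0\sqrt{\log n/\log\log n}}$ | $2^{\Theta(\sqrt{\log n/\log\log n})}$ | $O(\log^2 n)$ |
| $n^{2-\varepsilon}$, $\varepsilon\le c_0$ | $n^{\varepsilon/2-o(1)}$ | $n^{O(\varepsilon^2\log^2(1/\varepsilon))}$ |

**Theorem 2 (set intersection).** For a family of nonempty sets of total size at most $n$, the size of the intersection of any two sets can be returned within the bounds of Theorem 1, with $\log^3K$ in place of $\log^4K$.

Hence neither problem has a space lower bound $\tilde\Omega(n^2/T^C)$ for any constant $C$, even when $T$ is polylogarithmic.

The next theorem concerns the other end of the tradeoff. It lowers the nearly quadratic preprocessing of [8, 9] to almost linear while keeping a polynomial speedup.

**Theorem 3 (almost-linear space).** For every $\varepsilon\in(0,1)$ there is $\delta>0$ such that the following holds for all $N\times D$ zero-one matrices $X,Y$ with $N^\varepsilon\le D\le N^{1/\varepsilon}$.

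1. After $O(N^{1+\varepsilon}D)$ preprocessing time and space, any $\langle X_i,Y_j\rangle$ can be computed in time $O(D/N^\delta)$.
2. If $\Lambda$ is an $N\times N$ zero-one matrix with $m$ nonzero entries, the integer product $\Lambda Y$ can be computed in time $O(N^{1+\varepsilon}D+mD/N^\delta)$.

**Corollary 4.** For every $\varepsilon>0$ there is $\delta>0$ such that each of the following can be computed in time $O(n^{2+\varepsilon}+mn^{1-\delta})$ on graphs with $n$ vertices and $m$ edges:

* the transitive closure of a directed graph;
* the mode of the reachable sinks, for every vertex of a sink-colored DAG;
* all distances in an unweighted undirected graph.

The previous general bound for these problems was $\min(mn,n^\omega)$, up to subpolynomial factors. Even with $\omega\le 9/4$ (see [11]), this does not improve on $mn$ when $m\le n^{5/4}$.

### Relation to earlier techniques

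Storing a few shared products and computing a cheap correction for each query is the idea of [8]. Combined with a heavy/light split, their structure already contradicts the Strong SetDisjointness conjecture by a small power of $T$. I have not seen this stated, but the falsity of the conjecture should be credited to their work.

The recursion in Section 3 is a data-structure form of the one in [10]. Their base rule has size $2^{O(k)}$ and saves a factor $\Theta(k)$. Ours has size $2^{O(q\log q)}$ and saves a factor $2^q$. With their rule, the same recursion would save only $2^{O((\log\log n)^2)}$ at polylogarithmic query time, and would take time $n^{\Omega(\varepsilon/\log(1/\varepsilon))}$ in space $n^{2-\varepsilon}$. Our rule restricts characters to lines, as in matching vector codes [12].

Theorem 3 uses a different construction, built from Behrend's spheres [13] and an embedding in a group algebra in the spirit of Cohn and Umans [14].

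## 2. A halving identity with exponential sharing

Let $q\ge4$ be a multiple of $4$ and put $d=q^2$. Let $\mathbb F$ be a field containing a primitive $q$-th root of unity $\zeta$.

**Lemma 5.** There are an integer $M=2^{O(q\log q)}$ and an index set $Z$ with $|Z|\le M^2/2^q$, together with

* linear forms $A_z,B_z:\mathbb F^{M\times d}\to\mathbb F$ for $z\in Z$,
* sets $Z_{ij}\subseteq Z$ of size $d$ for $i,j\in[M]$, and
* linear maps $a_{ij},b_{ij}:\mathbb F^{M\times d}\to\mathbb F^{d/2}$ for $i,j\in[M]$,

such that for all $X,Y\in\mathbb F^{M\times d}$ and all $i,j$,
$$\langle X_i,Y_j\rangle=\frac1d\sum_{z\in Z_{ij}}A_z(X)B_z(Y)+\langle a_{ij}(X),b_{ij}(Y)\rangle.\tag{1}$$

*Proof.* **A set system.** Consider words of length $q$ over an alphabet of size $2^{12}$. At most $2^q2^{9q}$ of the $2^{12q}$ words agree with a given word in $q/4$ or more positions. Greedy selection therefore gives $4^q$ words, any two of which agree in fewer than $q/4$ positions.

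Regard a word as a set of (position, letter) pairs, and put $r=2^{12}q$. We obtain $4^q$ sets $E_p\subseteq[r]$ of size $q$ with
$$|E_p\cap E_{p'}|<q/4\qquad(p\ne p').$$

Let $G=\mathbb Z_q^r$ and let $v_p\in G$ be the indicator vector of $E_p$. A *$p$-line* is a set $\{x+tv_p:t\in\mathbb Z_q\}$. The $p$-lines partition $G$ into $q^{r-1}$ sets of size $q$.

For $0\le k<q$, let $s_{p,k}$ be the indicator vector of the first $k$ elements of $E_p$, and put $\chi_{p,k}(x)=\zeta^{\langle s_{p,k},x\rangle}$. Then
$$\chi_{p',k}(x+tv_p)=\chi_{p',k}(x)\,\zeta^{ct},\qquad
\begin{cases}c=k&\text{if }p'=p,\\ 0\le c<q/4&\text{if }p'\ne p,\end{cases}\tag{2}$$
where $c=\langle s_{p',k},v_p\rangle$.

**The forms.** Put $M=2^qq^{r-1}$. Split the rows of $X$ into $2^q$ groups of $q^{r-1}$ rows, and do the same for $Y$. Identify the $4^q$ indices $p$ with the pairs consisting of a group of $X$ and a group of $Y$.

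For each $p$, put each of its two groups in bijection with the $p$-lines. Let $i_p(x)$ and $j_p(x)$ be the rows of $X$ and $Y$ assigned to the $p$-line through $x$. Index the $d$ columns by pairs $(k,l)\in\{0,\dots,q-1\}^2$. For $x,y\in G$, define
$$A^p(x,y)=\sum_{k,l}X_{i_p(x)}[k,l]\,\chi_{p,k}(x)\chi_{p,l}(y),$$
$$B^p(x,y)=\sum_{k,l}Y_{j_p(y)}[k,l]\,\chi_{p,k}(x)^{-1}\chi_{p,l}(y)^{-1}.$$
Put $A=\sum_pA^p$ and $B=\sum_pB^p$. Let $Z=G\times G$, and let $A_z,B_z$ be the values of $A,B$ at $z$. Then
$$|Z|=q^{2r}=M^2q^2/4^q\le M^2/2^q.$$

**The identity.** A pair $(i,j)$ determines an index $p$ and two $p$-lines $\ell,\ell'$. Set $Z_{ij}=\ell\times\ell'$. On this set $i_p(x)=i$ and $j_p(y)=j$. The first case of (2) and orthogonality of characters give
$$\sum_{\ell\times\ell'}A^pB^p=d\,\langle X_i,Y_j\rangle.$$
We also have the pointwise identity
$$A^pB^p=AB-(A-A^p)B-A^p(B-B^p).$$

Fix $y_0\in\ell'$. Each $A^{p'}$ depends on $y$ only through the characters $\chi_{p',l}(y)$. By the second case of (2), for each $x\in\ell$ there are linear forms $\alpha_{x,c}$ with
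$$(A-A^p)(x,y_0+tv_p)=\sum_{0\le c<q/4}\alpha_{x,c}(X)\,\zeta^{ct}.$$
Consequently
$$\sum_{\ell\times\ell'}(A-A^p)B=\sum_{x\in\ell}\ \sum_{0\le c<q/4}\alpha_{x,c}(X)\Big(\sum_t\zeta^{ct}B(x,y_0+tv_p)\Big).$$
This is a sum of $d/4$ products, each of a linear form in $X$ and a linear form in $Y$.

Likewise, each $B^{p'}$ depends on $x$ only through the characters $\chi_{p',k}(x)^{-1}$. So $\sum_{\ell\times\ell'}A^p(B-B^p)$ is also a sum of $d/4$ such products. These $d/2$ products, scaled by $-1/d$, define $a_{ij}$ and $b_{ij}$. ∎

All these objects can be constructed with $M^{O(1)}$ operations.

## 3. Fast inner product queries

**Lemma 6.** Let $1\le t\le m$ and $D\le d2^m$. For $X,Y\in\mathbb F^{N\times D}$, inner product queries can be answered with
$$\text{space }\ O\!\left(\binom mt2^{-qt}N^2+2^{Cmq\log q}N\right)\quad\text{and time }\ O\!\left(mq^{2t}\sum_{u<t}\binom mu\right).$$
Here $C$ is an absolute constant, and field elements and field operations have unit cost.

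*Proof.* Pad with zeros so that $D=d2^m$ and $M^m$ divides $N$. This adds fewer than $M^m$ rows, which the second space term absorbs.

We build a tree of inner product instances. An instance at depth $l$ has $N/M^l$ rows per matrix and dimension $d2^{m-l}$. To expand it, cut both matrices into $M\times d$ blocks $X^{I,\rho}$ and $Y^{J,\rho}$, where $\rho\in[2^{m-l}]$ indexes the column blocks. Create two kinds of children.

* For each $z\in Z$, a *shared child* has rows $(A_z(X^{I,\rho}))_\rho$ and $(B_z(Y^{J,\rho}))_\rho$, indexed by $I$ and $J$. Pad them to dimension $d2^{m-l-1}$.
* For each $(i,j)\in[M]^2$, a *private child* has rows $(a_{ij}(X^{I,\rho}))_\rho$ and $(b_{ij}(Y^{J,\rho}))_\rho$. These have dimension $d2^{m-l-1}$.

Sum (1) over $\rho$. The query for row $i$ of block $I$ and row $j$ of block $J$ is then answered by asking the query $(I,J)$ in $d$ shared children and one private child.

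A node whose path from the root contains $t$ shared steps is a leaf, and we store all its answers. Every other node at depth $m$ is also a leaf, and we store its two matrices, which have dimension $d$.

**Space.** For a leaf of the first kind there are $\binom mt$ choices for the positions of the shared steps. Fix one choice, with the last shared step at depth $l$. The corresponding leaves hold
$$|Z|^t\,M^{2(l-t)}\,(N/M^l)^2\le 2^{-qt}N^2$$
answers in total. The tree has $O((2M^2)^m)$ nodes. Thus the remaining leaves, the child pointers and the sets $Z_{ij}$ occupy $2^{O(mq\log q)}N$ words.

**Time.** At depth $l$, a query visits at most $\binom lu d^u$ nodes whose paths contain $u<t$ shared steps. Each costs $O(d)$, including the lookups in children that store answers. Summing over $l\le m$ and $u<t$ gives the bound. ∎

**Lemma 7.** Inner product queries on zero-one matrices with at most $n$ rows and at most $K$ columns can be answered within the bounds of Theorem 2.

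*Proof.* Put $m=\lceil\log K\rceil$. Let $q_0$ be the largest multiple of $4$ satisfying $Cmq_0\log q_0\le\frac12\log n$. Then
$$q_0=\Theta\!\left(\frac1{\eta\log(1/\eta)}\right),$$
and $q_0\ge8$ if $c_0$ is small enough. For every $q\le q_0$, the second space term in Lemma 6 is at most $n^{3/2}\le n^2/K$.

For the value of $q$ chosen below, work modulo the least prime $P\equiv1\pmod{qK}$. Linnik's theorem gives $P\le(qK)^{O(1)}$, so field operations take constant time. The field contains a primitive $q$-th root of unity. Since $P>K$, the residues determine the integer inner products.

*Case $q_0\ge4m$.* Take $q=4m$ and $t=1$. The first space term is at most $m2^{-4m}n^2\le n^2/K$, and the time is $O(m^3)$. For small enough $c_0$, this case applies whenever $\log K\le c_0\sqrt{\log n/\log\log n}$.

*Case $q_0<4m$.* Take $q=q_0$ and $t=\lceil2m/q\rceil\le 6m/q$. Since $q\ge8$,
$$\sum_{u\le t}\binom mu\le(em/t)^t\le(eq/2)^t\le2^{qt/2}.$$
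The first space term is therefore at most $2^{-qt/2}n^2\le n^2/K$. Since $m\le qt\le q^t$, the time is
$$O\big(mq^{2t}(eq/2)^t\big)=q^{O(t)}=K^{O((\log q)/q)}=K^{O(\eta\log^2(1/\eta))}.$$

In both cases the tree has polynomial size and is built in polynomial time. ∎

## 4. Set intersection and range mode

*Proof of Theorem 2.* Call an element *heavy* if it lies in more than $n/K$ sets, and *light* otherwise. There are at most $n$ sets and fewer than $K$ heavy elements. Lemma 7 therefore counts the heavy elements common to two sets.

Let $\deg(x)$ be the number of sets containing $x$. The number of ordered pairs of sets that share a light element is at most
$$\sum_{x\text{ light}}\deg(x)^2\le\frac nK\sum_x\deg(x)\le\frac{n^2}K.$$
Store these pairs, with their numbers of common light elements, in a static dictionary with linear space and constant lookup time [15]. A query adds the two counts. ∎

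The next proof uses the usual split of colors by frequency, as in [16], and Fredman's trick of subtracting a reference coordinate [17].

*Proof of Theorem 1.* Write a query range as $(i,j]$ with $0\le i<j\le n$. Call a color *light* if it occurs at most $n/K$ times in the array, and *heavy* otherwise. We find the best color of each kind and return the better one.

**Light colors.** Let $g_i(j)$ be the largest frequency of a light color in $(i,j]$, with $g_i(j)=0$ for $j\le i$. As $j$ grows, $g_i$ is nondecreasing, rises in steps of one, and never exceeds $n/K$.

For each $i$, store the list of positions where $g_i$ rises, each with the color at that position. This color attains $g_i$ until the next rise. Also store $g_i(j)$ for every multiple $j$ of $K$. The total space is $O(n^2/K)$. The stored value at $K\lfloor j/K\rfloor$ locates the last rise at or before $j$ among $K+1$ consecutive list entries. Binary search finds it in $O(\log K)$ time.

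**Heavy colors.** Number the heavy colors $0,\dots,h-1$, where $h<K$. We may assume $h\ge1$. Store the prefix counts $P_c(x)$, the number of occurrences of $c$ in $(0,x]$, in $O(Kn)=O(n^2/K)$ words. Define
$$S_c(i,j)=K\big(P_c(j)-P_c(i)\big)+c.$$
The maximum of these scores encodes both a most frequent heavy color and its frequency.

For every pair $i'\le j'$ of multiples of $K$, store the color maximizing $S_c(i',j')$. Given a query, round both endpoints down to multiples of $K$ and retrieve the stored color $u$. Rounding changes each score by less than $K^2$. Hence
$$\Delta:=\max_cS_c(i,j)-S_u(i,j)\in[0,2K^2).$$
It remains to find $\Delta$.

For each heavy color $u$, position $x$ and integer $\theta\in[0,2K^2)$, form the sets
$$L_{u,\theta,x}=\big\{\big(c,\ K(P_c(x)-P_u(x))+e\big):0\le c<h,\ \theta\le e<2K^2\big\},$$
$$R_{u,x}=\big\{\big(c,\ K(P_c(x)-P_u(x))+c-u\big):0\le c<h\big\}.$$
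The sets $L_{u,\theta,i}$ and $R_{u,j}$ intersect exactly when $S_c(i,j)-S_u(i,j)\in[\theta,2K^2)$ for some $c$. For the retrieved color $u$, this is equivalent to $\Delta\ge\theta$. Binary search therefore finds $\Delta$ with $O(\log K)$ intersection queries.

The total size of these sets is at most $n'=\Theta(K^6n)$. Apply Theorem 2 with parameters $n'$ and $K'=K^{13}$. The space is $O(n'^2/K')=O(n^2/K)$, and $\log K'/\log n'=\Theta(\eta)$. After dividing $c_0$ by $13$, both time bounds follow. ∎

## 5. Almost-linear space

We now prove Theorem 3. We superimpose all rows of $X$ as one function on a group of size $N^{1+O(\varepsilon)}$, and do the same for $Y$. A query projects both functions onto a much smaller group. The projection leaves the entries of the two requested rows in place and moves all other entries into a polynomially small fraction of the positions. We then compute and subtract the interference at those positions.

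Constants in this section depend on $\varepsilon$, and we may assume that $N$ is large. The notation is independent of Sections 2–4.

### 5.1 A constant-size gadget

Fix a large integer $h$ and put $r=h^2$. Fix an odd integer $B\ge32h(h+1)r$. Put $q=B^{h+2}$ and $Q=\mathbb Z_q^h$.

**Lemma 8.** There exist

* a set $U$ with $B^{h(r-3)}/r\le|U|\le q^r$,
* vectors $s_u\in\mathbb Z_q^r$ and linear maps $\psi_u:\mathbb Z_q^r\to Q$ for $u\in U$, and
* functions $w:Q\to\mathbb Z_{\ge0}$ and $\sigma:Q\to\{-1,0,1\}$

with the following properties:

(a) $\psi_u(s_u)=0$ for every $u$.

(b) If $u\ne v$ and $\sigma(k)\ne0$, then $w\big(k+\sigma(k)\psi_u(s_v)\big)\le w(k)-1$.

(c) $\sigma$ vanishes on at most a $1/(16h)$ fraction of $Q$.

*Proof.* The vectors in $\{0,\dots,B^h-1\}^{r-1}$ have at most $rB^{2h}$ distinct Euclidean norms. Let $U$ be a largest class of equal norm. It has the stated size.

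Expand each $u\in U$ coordinatewise in base $B$ as $u=\sum_{t=0}^{h-1}B^tu^{(t)}$. Working first over the integers, define
$$s_u=(u,1),\qquad \psi_u(x,x_0)=\big(\langle u^{(t)},x_0u-x\rangle\big)_{0\le t<h},\qquad \lambda(k)=\sum_{t=0}^{h-1}B^tk_t.$$
Property (a) is immediate.

Put $\rho=rB^{h+1}$. Every coordinate of $\psi_u(s_v)$ has absolute value at most $\rho$. If $u\ne v$, equality of the norms gives
$$\lambda(\psi_u(s_v))=\langle u,u-v\rangle=\tfrac12\|u-v\|^2\in[1,\rho B^{h-1}].\tag{3}$$

Identify $Q$ with the integer box $[-\frac{q-1}2,\frac{q-1}2]^h$, and let $w(k)=|\lambda(k)|$. Set $\sigma(k)=-\operatorname{sign}\lambda(k)$ if
$$\|k\|_\infty\le\tfrac{q-1}2-\rho\quad\text{and}\quad|\lambda(k)|\ge\rho B^{h-1},$$
and set $\sigma(k)=0$ otherwise.

The first condition keeps $k+\sigma(k)\psi_u(s_v)$ inside the box. By (3) and the second condition, $\lambda$ moves toward zero by at least one and does not pass zero. This proves (b).

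The first condition fails on at most a $2h\rho/q$ fraction of $Q$. Once $k_0,\dots,k_{h-2}$ are fixed, the second fails for at most $2\rho$ values of $k_{h-1}$. The total failing fraction is at most $(2h+2)r/B\le1/(16h)$. This proves (c). ∎

### 5.2 Amplification

Put $\nu=|U|^{1-1/h}/2$ and $L=\lceil\log_\nu N\rceil$, and define the groups
$$H=(\mathbb Z_q^r)^L,\qquad V=Q^L.$$
We have $\nu\ge B^{(h-1)(h^2-3)-1}$ and $q^r=B^{h^2(h+2)}$. Thus $q^r=\nu^{1+O(1/h)}$, with an absolute implied constant. Also $|V|=|H|^{1/h}$ and $|H|\ge N$. We can therefore choose $h$ so large that
$$|H||V|^4=O(N^{1+\varepsilon/2}),\qquad |V|^2=O(N^{\varepsilon/4}).\tag{4}$$

A Hamming ball of radius $L/h$ in $U^L$ has at most $2^L|U|^{L/h}=|U|^L/\nu^L\le|U|^L/N$ points. Repeatedly choose an unmarked word and mark its ball. In time $\tilde O(|H|)$ this produces $N$ words, any two of which differ in more than $L/h$ positions.

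For $i\in[N]$, let $s_i\in H$ and $\psi_i:H\to V$ consist of the vectors and maps of Lemma 8 for the letters of the $i$-th word, one in each of the $L$ blocks. For $k=(k_1,\dots,k_L)\in V$, put
$$w(k)=\sum_tw(k_t),\qquad\sigma(k)=(\sigma(k_1),\dots,\sigma(k_L)).$$
The vector $\sigma(k)$ acts on $H$ and on $V$ by blockwise multiplication. This action commutes with every $\psi_i$.

Let $\mu$ be the mean of $w$ on $Q$. Define
$$V_+=\Big\{k\in V:\ w(k)\le\mu L+\tfrac L{4h}\ \text{ and }\ \sigma(k)\text{ has at most }\tfrac L{4h}\text{ zeros}\Big\},$$
$$J=\Big\{k\in V:\ w(k)\le\mu L-\tfrac L{2h}\Big\}.$$

**Lemma 9.** There is a constant $\delta\in(0,\varepsilon/2]$ such that $|V_+|\ge|V|/2$ and $|J|\le|V|N^{-2\delta}$. Moreover, $\psi_i(s_i)=0$ for every $i$, and
$$k+\sigma(k)\psi_i(s_{i'})\in J\qquad\text{for all }k\in V_+\text{ and }i'\ne i.\tag{5}$$

*Proof.* For uniform $k\in V$, the weight $w(k)$ is a sum of $L=\Theta(\log N)$ independent bounded variables. By Hoeffding's inequality, it deviates from $\mu L$ by at least $L/(4h)$ with probability $e^{-\Omega(L)}$. This gives the bound on $|J|$.

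By Lemma 8(c) and Markov's inequality, the second condition defining $V_+$ fails with probability at most $1/4$. The first fails with probability $o(1)$. Hence $|V_+|\ge|V|/2$.

Lemma 8(a) gives $\psi_i(s_i)=0$. For (5), there are more than $3L/(4h)$ blocks $t$ in which the two words differ and $\sigma(k_t)\ne0$. Each loses at least one unit of weight, by Lemma 8(b). All other blocks are unchanged. The resulting weight is at most $\mu L+\frac L{4h}-\frac{3L}{4h}=\mu L-\frac L{2h}$. ∎

### 5.3 Interpolation on a downset

We need a standard trimmed transform, in the style of [18]. Order $Q$ totally by nondecreasing $w$. In the product order on $Q^{2L}$, both $J\times V$ and $V\times J$ are *downsets*: they are closed under decreasing a coordinate.

**Lemma 10.** Let $\Phi$ be an invertible matrix with columns indexed by $Q$, and let $\mathcal D\subseteq Q^{2L}$ be a downset. Every vector $a$ supported on $\mathcal D$ can be recovered from a fixed set of $|\mathcal D|$ entries of $\Phi^{\otimes2L}a$ by a fixed linear circuit of size $O(L|\mathcal D|)$.

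*Proof.* By Gaussian elimination, we can order the rows of $\Phi$, and so identify them with $Q$, such that $\Phi=\Phi_1\Phi_2$ with $\Phi_1$ lower triangular and $\Phi_2$ upper triangular. We read the entries indexed by $\mathcal D$.

Applying an upper triangular matrix along one coordinate preserves the property of being supported on $\mathcal D$. In particular, $a'=\Phi_2^{\otimes2L}a$ is supported on $\mathcal D$. When a lower triangular matrix is applied along one coordinate, the output on $\mathcal D$ depends only on the input on $\mathcal D$.

So we recover $a'$ by applying $\Phi_1^{-1}$ along each coordinate in turn, and then recover $a$ by doing the same with $\Phi_2^{-1}$. Every pass uses only entries in $\mathcal D$ and costs $O(|Q||\mathcal D|)$, where $|Q|$ is a constant. ∎

The circuits for our two downsets can be built in time $\tilde O(|V|^2)$.

### 5.4 Proof of Theorem 3

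Choose a prime $P\equiv1\pmod q$ with $N+D<P=O(N+D)$. It exists by the prime number theorem for the fixed modulus $q$, and a sieve finds it. All integer outputs lie in $[0,P)$, so we may work in $\mathbb F_P$. Let $\zeta$ be a primitive $q$-th root of unity in this field. For a function $f$ on a power of $\mathbb Z_q$, write
$$\hat f(z)=\sum_xf(x)\zeta^{\langle x,z\rangle}.$$
The FFT computes this transform in near-linear time.

Split the columns into $R\le4D/|V|^2+1$ chunks of $|V_+|^2$ columns, padding with zeros. Within a chunk, regard each row $X_i$ or $Y_j$ as a function on $V\times V$ supported on $V_+\times V_+$. We suppress the chunk index.

**Preprocessing.** Let $\Gamma=H\times V\times V$. Do the following for every pair $(\tau,\tau')\in V^2$.

For $i,j\in[N]$ and $k,l\in V_+$, define points of $\Gamma$ by
$$\alpha(i,k,l)=\big(\sigma(k)s_i,\ k,\ l-\sigma(k)\tau\big),$$
$$\beta(j,k,l)=\big(\sigma(l)s_j,\ k-\sigma(l)\tau',\ l\big).$$
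For each chunk, form $f:\Gamma\to\mathbb F_P$ by adding $X_i(k,l)$ at position $\alpha(i,k,l)$, for all $i,k,l$. Form $g$ in the same way from $Y$ and $\beta$. Store $\hat f$ and $\hat g$ for every chunk. Also store the single table
$$F(z)=\sum_{\text{chunks}}\hat f(z)\hat g(-z),\qquad z\in\Gamma.$$

Finally, store the $N$ words, and store every row $X_i,Y_j$ of every chunk together with its Fourier transform on $V\times V$.

By (4), the total time and space are
$$\tilde O(|V|^2R|\Gamma|)=\tilde O(D|H||V|^4)=O(N^{1+\varepsilon}D).$$

**Query.** Given $(i,j)$, use the tables for $\tau=\psi_j(s_i)$ and $\tau'=\psi_i(s_j)$. Define the linear map
$$\varphi:\Gamma\to V\times V,\qquad\varphi(x,k,l)=\big(k+\psi_i(x),\ l+\psi_j(x)\big).$$
Since $\psi_i(s_i)=\psi_j(s_j)=0$, our choice of $\tau$ and $\tau'$ gives
$$\varphi(\alpha(i,k,l))=(k,l)=\varphi(\beta(j,k,l)).$$
By (5), the first coordinate of $\varphi(\alpha(i',k,l))$ lies in $J$ for every $i'\ne i$. Likewise, the second coordinate of $\varphi(\beta(j',k,l))$ lies in $J$ for every $j'\ne j$.

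Let $\varphi_*f$ denote the function obtained by summing $f$ over each fiber of $\varphi$. In every chunk we therefore have
$$\varphi_*f=X_i+a,\qquad\varphi_*g=Y_j+b,$$
where $a$ is supported on $J\times V$ and $b$ is supported on $V\times J$.

Since $\widehat{\varphi_*f}(\xi)=\hat f(\varphi^{\mathsf T}\xi)$, Parseval's identity gives
$$\sum_{\text{chunks}}\langle X_i+a,\ Y_j+b\rangle=\frac1{|V|^2}\sum_{\xi\in V\times V}F(\varphi^{\mathsf T}\xi).$$
The requested inner product is thus
$$\frac1{|V|^2}\sum_{\xi\in V\times V}F(\varphi^{\mathsf T}\xi)-\sum_{\text{chunks}}\big(\langle a,Y_j\rangle+\langle X_i,b\rangle+\langle a,b\rangle\big).\tag{6}$$

The first sum costs $\tilde O(|V|^2)$. For the second, each value
$$\hat a(\xi)=\hat f(\varphi^{\mathsf T}\xi)-\hat X_i(\xi)$$
is available in $\tilde O(1)$ time. The Fourier matrix of $V\times V$ is the $2L$-th Kronecker power of the Fourier matrix of $Q$. Lemma 10 therefore recovers $a$ in time $\tilde O(|J||V|)$, and similarly $b$. The three inner products in (6) are sums over the supports of $a$ and $b$, so they cost the same.

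By Lemma 9, equation (4) and $D\ge N^\varepsilon$, the query time is
$$\tilde O(|V|^2+R|J||V|)=\tilde O(N^{\varepsilon/4}+DN^{-2\delta})=O(D/N^\delta).$$
This proves part 1.

For part 2, fix $Y$. Consider the preprocessing followed by the $m$ queries $(i,j)$ with $\Lambda_{ij}=1$. Its control flow does not depend on $X$, and every operation involving $X$ is linear in $X$. Within the claimed time we can therefore write down a linear circuit, with coefficients depending on $Y$, for the map
$$X\longmapsto\big(\langle X_i,Y_j\rangle\big)_{\Lambda_{ij}=1}.$$
Reversing the wires of a linear circuit computes the transposed map with the same number of wires (the transposition principle [19]). On the all-ones input, the transposed map returns the matrix with rows $\sum_j\Lambda_{ij}Y_j$. This is $\Lambda Y$. ∎

## 6. Proof of Corollary 4

Assume $\varepsilon<1$. Let $N\le n$ and $n^\varepsilon\le D\le n$. We claim that an $N\times N$ zero-one matrix with $m'$ nonzero entries can be multiplied by an $N\times D$ zero-one matrix in time
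$$O\big(D(Nn^\varepsilon+m'n^{-\varepsilon\delta})\big).\tag{7}$$
If $N\le n^\varepsilon$, then $m'\le Nn^\varepsilon$ and direct multiplication suffices. Otherwise Theorem 3 applies.

**Transitive closure and DAG modes.** Contract the strongly connected components and sort the vertices topologically. Give each vertex a zero-one row of length $n$, initially marking only itself. Process the whole order recursively. An interval with more than one vertex is handled in three steps:

1. Process its second half.
2. Multiply the adjacency matrix from the first half to the second half by the rows of the second half. Mark the nonzero entries of the result in the rows of the first half.
3. Process its first half.

When a call begins, all edges from its interval to later vertices have been accounted for. By induction, the rows of the interval are the reachability sets when the call ends.

Each edge occurs in one product and each vertex in $O(\log n)$ products. By (7) with $D=n$, the time is $\tilde O(n^{2+\varepsilon}+mn^{1-\varepsilon\delta})$. Counting the sink colors in each row then gives all DAG modes in $O(n^2)$ additional time.

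**Distances.** We combine the degree split of [20] with simultaneous breadth-first search from nearby sources, as in [21]. Assume the graph is connected, and put $D=\lceil n^\varepsilon\rceil$. Call a vertex *high* if its degree is at least $D$, and *low* otherwise.

Greedy set cover finds $\tilde O(n/D)$ vertices whose neighborhoods cover all high vertices. We can therefore partition the high vertices into $\tilde O(n/D)$ groups, each of size at most $D$ and each with a common neighbor $z$.

For each group, compute the breadth-first layers from $z$. A vertex at distance $t$ from a member of the group lies in layer $t-1$, $t$ or $t+1$. Hence round $t$ of the searches from all members is one product (7), on the subgraph induced by layers $t-2,\dots,t+2$. Each vertex and edge occurs in at most five rounds. Summing over the groups, all distances from high vertices are found in time
$$\tilde O(n^{2+\varepsilon}+mn^{1-\varepsilon\delta}+mn/D).$$

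For a low source $s$, run Dijkstra's algorithm on the at most $nD$ edges that have a low endpoint, together with an edge from $s$ to each high vertex weighted by its known distance. This is correct because, after the last high vertex of a shortest path, every edge has a low endpoint. These runs take $\tilde O(n^{2+\varepsilon})$ time in total.

Renaming $\varepsilon$ and $\delta$ absorbs the logarithmic factors. ∎

## 7. What remains open

Theorem 1 requires $K\le n^{c_0}$, so it does not improve the roughly $\sqrt n$ query time for range mode in linear space. Theorem 3 reaches almost-linear space for dense set intersection instances, but I do not know how to extend it to arbitrary arrays. Our query times are also not constant, so the conjecture that constant-time set disjointness needs $\tilde\Omega(n^2)$ space [6] is not settled here. The constants $c_0$ and $\delta$ are very small, and the constructions are not practical.
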